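# Large finite clusters in the vacant set of random interlacements and of random walk on the torus

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every $d\ge3$ and every non-critical level $u>0$, we find the exact exponential rate for the probability that the vacant cluster of the origin is finite and has at least $n$ sites. We prove that such a cluster is asymptotically spherical. The rate depends on $u$ only through $|\sqrt u-\sqrt{u_*}|$. As a consequence we find the asymptotic size of the largest subcritical component, and of the second largest supercritical component, left vacant by random walk on a torus. The same method gives a full large deviation principle for bulk averages of arbitrary bounded local observables, and the cost of a deficit of the infinite cluster.

## 1. Results

Let $d\ge 3$ and $\kappa=(d-2)/d$. Under $\mathbb P^u$, let $\ell=(\ell_x)_{x\in\mathbb Z^d}$ be the occupation field of continuous-time random interlacements at level $u$. Let $\mathcal V=\{\ell=0\}$ be the vacant set, $\mathcal C$ the vacant cluster of the origin, and $\mathcal C_\infty$ the set of sites in an infinite vacant cluster. Write $\eta(u)=\mathbb P^u[|\mathcal C|=\infty]$, let $u_*\in(0,\infty)$ be the critical level, and put $a=\sqrt{u_*}$.

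Let $D^1$ be the space of functions on $\mathbb R^d$ that vanish at infinity and have finite energy $\mathcal D(w)=\frac1{2d}\int|\nabla w|^2$. For $r\in\mathbb R$ and $s>0$ define
$$\Theta(r)=\eta\big((a-r)_+^2\big),\qquad \Lambda(s)=\inf\Big\{\mathcal D(w):\ w\in D^1,\ \int_{\mathbb R^d}\Theta(w-s)\,dz\ge1\Big\}.$$

**Theorem 1 (volume and shape).** Let $u>0$, $u\ne u_*$, and $s=|\sqrt u-a|$. Then $0<\Lambda(s)<\infty$ and, for every sequence $u_n\to u$,
$$\lim_{n\to\infty}n^{-\kappa}\log\mathbb P^{u_n}[\,n\le|\mathcal C|<\infty\,]=-\Lambda(s).$$
The set $\mathcal M$ of minimizers for $\Lambda(s)$ is non-empty, and each minimizer is a translate of a radial non-increasing function. Under $\mathbb P^u[\,\cdot\mid n\le|\mathcal C|<\infty]$, the bounded-Lipschitz distance from
$$\frac1n\sum_{x\in\mathcal C}\delta_{x/n^{1/d}}\qquad\text{to the set}\qquad\{\Theta(w-s)\,dz:\ w\in\mathcal M\}$$
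tends to $0$ in probability.

Thus, in both phases, the rescaled cluster fills a Euclidean ball with a radial density.

**Theorem 2 (the torus).** Run simple random walk on $(\mathbb Z/N\mathbb Z)^d$ for $\lfloor uN^d\rfloor$ steps, with $u,s$ as above. Let $M_1\ge M_2$ be the sizes of the two largest components of the unvisited set. The following limits hold in probability.

* If $u>u_*$, then $M_1/(\log N)^{d/(d-2)}\to (d/\Lambda(s))^{d/(d-2)}$.
* If $u<u_*$, then $M_1/N^d\to\eta(u)$ and $M_2/(\log N)^{d/(d-2)}\to (d/\Lambda(s))^{d/(d-2)}$.

Call $\varphi:\mathbb R^d\to[0,\infty)$ a *profile* if $\varphi-\sqrt u\in D^1$.

**Theorem 3 (bulk deviations).** Let $u>0$.

(a) Let $F_1,\dots,F_k$ be bounded measurable functions of finitely many coordinates of $\ell$, and let $\theta_i(v)=\mathbb E^v[F_i]$. Let $\chi_1,\dots,\chi_k$ be Riemann integrable with compact support. Then
$$Y_N=\Big(N^{-d}\sum_x\chi_i(x/N)F_i(\ell_{x+\cdot})\Big)_{i\le k}$$
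satisfies a large deviation principle under $\mathbb P^u$, with speed $N^{d-2}$ and good rate function
$$I(y)=\inf\{\mathcal D(\varphi):\varphi\text{ a profile},\ Y(\varphi)=y\},\qquad Y(\varphi)=\Big(\int\chi_i\,\theta_i(\varphi^2)\Big)_{i\le k}.$$

(b) Let $u<u_*$, $0<\nu<\eta(u)$ and $\underline\eta=\eta1_{[0,u_*)}$. Then
$$\lim_N N^{2-d}\log\mathbb P^u\big[\,|\mathcal C_\infty\cap[-N,N]^d|\le\nu(2N+1)^d\,\big]=-J,$$
where $J$ is the infimum of $\mathcal D(\varphi)$ over profiles with $2^{-d}\int_{[-1,1]^d}\underline\eta(\varphi^2)\le\nu$.

We do not assume that $\eta$ is continuous at $u_*$. We do not prove that the minimizer for $\Lambda(s)$ is unique up to translation.

### Previous results

*Finite clusters.* Duminil-Copin, Goswami, Rodriguez, Severo and Teixeira [DGRST] proved sharpness of the phase transition. Goswami, Rodriguez and Shulzhenko [GRS1, GRS2] proved supercritical local uniqueness and found the decay of the truncated two-point function. For the volume, their bounds give $\exp(-cn^{1/d})$ when $d\ge4$ and $\exp(-cn^{1/3}/\log n)$ when $d=3$. Their three-dimensional two-point rate also depends only on $|\sqrt u-\sqrt{u_*}|$.

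For level sets of the Gaussian free field, Panagiotis and Severo [PS] proved an upper bound $\exp(-cn^\kappa)$ and left the constant open. Sznitman [S3] treated the holes left by a thickened cluster, where the density inside the hole plays no role. To my knowledge, the constant and the shape in Theorem 1 were not known in either phase of either model. Theorem 1 is the counterpart for interlacements of the Wulff theorem for Bernoulli percolation [Ce].

*The torus.* This problem goes back to Benjamini and Sznitman [BS]; see also [TW]. By [DGRST], $M_1$ is at most an unspecified power of $\log N$ when $u>u_*$. When $u<u_*$, they show that $M_1\ge(\eta(u)-o(1))N^d$ and that large components merge if $u$ is slightly lowered. They state the expectation that all other components are small. Theorem 2 confirms this, with the exact exponent and constant.

*Bulk deviations.* Li and Sznitman [LS2] treated the linear observable $\ell_0$. Sznitman [S1] treated upward deviations of one non-decreasing $F$, and explained in Remark 5.5 that his upper bound does not extend to downward deviations. In [S2] he proved the analogue of Theorem 3(b) for connection to the boundary of a box of comparable size; his bounds match by [DGRST]. He left the infinite cluster open [S2, Remark 5.2 2)].

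### Method

Everything rests on a structure theorem, Theorem 5.1. Outside an event of probability about $e^{-tN^{d-2}}$, there is a function $f$ of energy at most $tN^{d-2}$ such that the configuration near $x$ looks like a typical interlacement at level $f(x)^2$. This holds pointwise, in a window of any polynomial size, with at most $N^{d-3/2}$ exceptions. The exceptional set is much smaller than a macroscopic surface, so we may cut and paste $f$ along the boundary of a cluster at no cost. This replaces the solidification and enlargement-of-obstacles arguments of [NS, S2]. Reflecting $f$ about $a$ inside the cluster explains the symmetry between the phases.

Several ingredients have antecedents. Lemma 3.1 is a two-sided version of the superharmonic-majorant bound of [S1], based on the Donsker–Varadhan martingale. Excursion decoupling is used in [PT, S1]; we use a density bound in place of a coupling. Lemma 6.1 is an elementary case of the idea behind Ambrosio's compactness theorem for SBV functions. The lower bounds use tilted interlacements [LS1], and a non-monotone tilt also appears in [GRS2].

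## 2. Notation and quoted facts

Lattice distances are in the sup-norm, $B(x,r)$ is the lattice ball, and $B_r=B(0,r)$. Walks jump at rate $1$ and have generator $\Delta$. We write $G=(-\Delta)^{-1}$, $G_U$ for the Green function killed outside $U$, and $H_K,T_K$ for entrance and exit times. The equilibrium measure of $K$ is $e_K$, and $\tilde e_K=e_K/\mathrm{cap}\,K$. Put
$$\mathcal E(h)=\frac1{2d}\sum_{\{x,y\}:\,x\sim y}(h(x)-h(y))^2 .$$
The functions of finite energy that tend to $0$ at infinity form a Hilbert space $\mathcal H$. On $\mathcal H$ we have the Sobolev inequality $\|h\|^2_{2/\kappa}\le C\mathcal E(h)$, and $\mathcal E(h,G\mu)=\langle h,\mu\rangle$ for finitely supported $\mu$.

Given an integer scale $L$, we write $\bar h(x)$ for the average of $h$ over $B(x,L)$. A quantity is *negligible* if it decays faster than every power of $L$. Constants may depend on fixed parameters, but not on $L$, $N$ or $n$.

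**(F1) Poisson description** [S0]. Under $\mathbb P^u$, the trajectories that hit a finite set $K$, seen from their first entrance, are a Poisson$(u\,\mathrm{cap}K)$ number of independent walks started from $\tilde e_K$.

**(F2) Sharpness** ([DGRST, Theorem 1.2], [GRS1, Theorem 1.1]). The following hold uniformly for $v$ in a compact subset of $[0,\infty)\setminus\{u_*\}$. First,
$$\mathbb P^v[r\le\operatorname{diam}\mathcal C<\infty]\le Ce^{-r^c}.$$
Second, if $v<u_*$, then with probability at least $1-Ce^{-r^c}$ any two clusters of $\mathcal V\cap B_r$ of diameter at least $r/10$ are connected in $\mathcal V\cap B_{2r}$.

The function $\eta$ is a decreasing limit of continuous one-arm probabilities. So it is upper semicontinuous, and by (F2) it is continuous on $[0,u_*)$. Hence $\Theta$ is non-decreasing and upper semicontinuous. It vanishes on $(-\infty,0)$, is positive on $(0,\infty)$, and equals $1$ on $[a,\infty)$.

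**(F3) Tilting** ([LS1]; see [S1, (1.14), Lemma 1.2, (4.31)]). Let $f>0$ equal $\sqrt u$ off a finite set, and put $V_f=-\Delta f/f$. Then $\mathbb P_f=e^{\langle\ell,V_f\rangle}\mathbb P^u$ is a probability measure with relative entropy $\mathcal E(f)$. For all large boxes $K$, (F1) holds under $\mathbb P_f$ for the walk with jump rates $f(y)/(2df(x))$. If $G_f$ is the Green operator of this walk and $V$ is finitely supported with $\|G_f|V|\|_\infty<1$, then
$$\mathbb E_f\,e^{\langle\ell,V\rangle}=\exp\langle f^2V,(I-G_fV)^{-1}1\rangle .\tag{2.1}$$

If $c\le f\le C$, the Nash inequality bounds the heat kernel of this walk by $Ct^{-d/2}$. Therefore
$$\|G_f1_{B(x,r)}\|_\infty\le Cr^2\qquad(r\ge1).\tag{2.2}$$

## 3. Approximating the local level by a function of small energy

**Lemma 3.1.** Let $K$ be finite, and let $\alpha\le\beta$ be functions on $K$ with $0\le\alpha<\infty$ and $0<\beta\le\infty$. Let $f$ be the unique minimizer of $\mathcal E$ on $\sqrt u+\mathcal H$ subject to $\alpha\le f\le\beta$ on $K$. Then
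$$\mathbb P^u[\alpha^2\le\bar\ell\le\beta^2\text{ on }K]\le e^{-\mathcal E(f)}.$$

*Proof.* Truncation does not increase the energy, so uniqueness gives
$$0<\sqrt u\wedge\min\beta\le f\le\sqrt u\vee\max\alpha.\tag{3.1}$$
The charge $\mu=-\Delta f$ vanishes off $K$, so $f=\sqrt u+G\mu$. By minimality, $f=\alpha$ where $\mu>0$ and $f=\beta$ where $\mu<0$. Put $V=\mu/f$. On the event in the lemma, $\bar\ell\,V\ge\mu f$ at every site.

The process $f(X_t)\exp\int_0^tV(X_r)dr$ is a positive martingale, and $f(X_t)\to\sqrt u$. Fatou's lemma gives $E_x\exp\int_0^\infty V(X_r)dr\le f(x)/\sqrt u$. By (F1), and since $Ge_K=1$ on $K$,
$$\log\mathbb E^ue^{\langle\ell,V\rangle}\le\sqrt u\,\langle e_K,G\mu\rangle=\sqrt u\,\langle\mu,1\rangle .$$
By Jensen's inequality and translation invariance, the same bound holds with $\bar\ell$ in place of $\ell$. Markov's inequality now bounds the probability by $\exp(-\langle\mu,f-\sqrt u\rangle)=e^{-\mathcal E(f)}$. ∎

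**Proposition 3.2.** Fix $p$ and an integer $A$. For large $L$, every $0<u\le A^2$ and every $W\subset\mathbb Z^d$ with $|W|\le L^p$, there is a random $f\in\sqrt u+\mathcal H$ with values in $[0,A]$ such that
$$A\wedge\min_{B(x,L)}\sqrt{\bar\ell}-CL^{-1/4}\ \le\ f(x)\ \le\ \max_{B(x,L)}\sqrt{\bar\ell}+CL^{-1/4}\qquad\text{for all }x\in W,\tag{3.2}$$
and $\mathbb P^u[\mathcal E(f)\ge t]\le2\exp(-(1-L^{-1/4})t)$ for all $t\ge0$.

*Proof.* Let $\Gamma=L^{-1}\mathbb Z\cap[0,A]$. For $x\in W$, let $\alpha_x$ be the largest element of $\Gamma$ not exceeding $\min_{B(x,L)}\sqrt{\bar\ell}$. Let $\beta_x$ be the smallest element of $\Gamma\cup\{\infty\}$ strictly above $\max_{B(x,L)}\sqrt{\bar\ell}$.

For $S\subset W$, let $f_S$ minimize $\mathcal E$ on $\sqrt u+\mathcal H$ subject to $\alpha_x\le f_S\le\beta_x$ on $B(x,L)$ for all $x\in S$. These constraints are compatible, because $\sqrt{\bar\ell}$ satisfies them. Choose $S$ to maximize
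$$\mathcal E(f_S)-\sqrt L\,|S|,$$
and set $f=\overline{f_S}$. Then $0\le f\le A$ by (3.1), and $\mathcal E(f)\le\mathcal E(f_S)$ by convexity.

Let $x\in W$ and $h=f_{S\cup\{x\}}-f_S$. The function $f_S$ minimizes the energy on a convex set containing $f_{S\cup\{x\}}$. Hence
$$\mathcal E(h)\le\mathcal E(f_{S\cup\{x\}})-\mathcal E(f_S)\le\sqrt L .$$
If $\pi$ is the uniform law on $B(x,L)$, then
$$\bar h(x)^2=\mathcal E(h,G\pi)^2\le\mathcal E(h)\langle\pi,G\pi\rangle\le CL^{1/2}L^{2-d}\le CL^{-1/2}.$$
The average of $f_{S\cup\{x\}}$ over $B(x,L)$ lies in $[\alpha_x,\beta_x]$, so (3.2) follows. When $\beta_x=\infty$, the upper bound holds because $f\le A$.

Comparison with the empty set gives $\mathcal E(f_S)\ge\sqrt L|S|$. The datum $(S,(\alpha_x,\beta_x)_{x\in S})$ determines $f_S$. By Lemma 3.1, a given datum occurs with probability at most $e^{-\mathcal E(f_S)}$. Summing over data with $|S|=k$,
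$$\mathbb P^u[\mathcal E(f_S)\ge t]\le e^{-(1-L^{-1/4})t}\sum_{k\ge0}\big(|W|(AL+2)^2\big)^ke^{-kL^{1/4}}.$$
The sum is at most $2$ for large $L$. ∎

## 4. Local equilibrium

Fix an integer $A\ge1$ and put
$$B=B_{4L},\quad R=L^{2d},\quad U=B_R,\quad b=\mathrm{cap}\,B\asymp L^{d-2},\quad m=\lceil A^2b\rceil .$$
Let $Q$ be the law of a walk started from $\tilde e_B$ and stopped on leaving $U$.

The *excursions at $x$* are the successive pieces of trajectory from an entrance in $x+B$ to the next exit from $x+U$, translated by $-x$. Interlacement trajectories are ordered by independent uniform labels. If there are fewer than $m$ excursions at $x$, we pad the list with independent samples from $Q$.

**Lemma 4.1.** Let $S$ be a finite set of sites at mutual distances greater than $3R$. Consider any of the following:

* the measure $\mathbb P^v$;
* the measure $\mathbb P_f$, with $f$ constant on $B(x,R+1)$ for each $x\in S$;
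* a walk run forever on a torus of side greater than $3R$, started outside $S+U$.

Then the joint law of the first $m$ excursions at the sites of $S$ has a density with respect to $Q^{\otimes m|S|}$ that lies between $(1-CL^{-3/2})^{|S|}$ and $(1+CL^{-3/2})^{|S|}$.

*Proof.* Put $\delta=\sqrt{L/R}$, so that $m\delta\le CL^{-3/2}$. We first show that for $|z|=R$ and $y\in B$,
$$P_z[H_B<T_U,\ X_{H_B}=y]=(1+O(\delta))\,G_U(0,z)\,e_B(y).\tag{4.1}$$
Let $T$ be the exit time from $B_{\sqrt{LR}}$. By reversibility, the left side equals
$$E_y[G_{U\setminus B}(X_T,z);\ \text{no return to }B\text{ before }T].$$
The function $G_U(\cdot,z)$ is positive and harmonic in $B_{R-1}$. By the Harnack and gradient estimates [La, Theorems 1.7.1–1.7.2], it equals $(1+O(\delta))G_U(0,z)$ on $B_{\sqrt{LR}+1}$. From $X_T$, the walk hits $B$ with probability $O(\delta)$. It follows that $G_{U\setminus B}(X_T,z)=(1+O(\delta))G_U(0,z)$, and that the probability of no return before $T$ is $(1+O(\delta))e_B(y)$. This proves (4.1).

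List the excursions at all sites of $S$ in chronological order, with the padding last. Condition on the history up to the end of an excursion. Decompose according to the last entrance in $x+U$ before the next excursion. The probability that the next excursion is genuine and starts at $x+y$ is then a sum of the quantities (4.1), with non-negative weights that do not depend on $y$. So, given also the site of the next excursion and whether it is genuine, its law has density $1+O(\delta)$ with respect to $Q$. The same applies to the first excursion.

For a set of arrays of excursions, consider its conditional probability under $Q^{\otimes m|S|}$ given the entries revealed so far. Exactly $m|S|$ entries get revealed. Each of them multiplies the expectation of this quantity by $1+O(\delta)$. ∎

Let $Q_j$ be the law of the occupation field on $B$ of $j$ independent $Q$-excursions. For $0\le j\le m$ and every event $E$ depending on $\ell|_B$,
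$$Q_j[E]\le C\sqrt m\ \mathbb P^{j/b}[E].\tag{4.2}$$
Indeed, under $\mathbb P^{j/b}$ exactly $j$ trajectories hit $B$ with probability at least $c/\sqrt m$. Given their first excursions, none returns to $B$ with probability at least $1-Cm(L/R)^{d-2}\ge1/2$.

Call a site $y$ *long* if it is connected in $\mathcal V$ to a site at distance $L$ from $y$. Every site of a cluster with more than $|B_L|$ sites is long. Let $\lambda(x)$ be the fraction of long sites in $B(x,L)$.

Given $\gamma>0$, call a field on $B$ *$v$-typical* if the following five conditions hold. Condition (T2) is needed only for Theorem 3(a).

* **(T1)** $|\bar\ell-v|\le L^{-1/4}$ on $B_L$.
* **(T2)** The average of each $F_i(\ell_{x+\cdot})$ over $x\in B_L$ is within $L^{-1/4}$ of $\theta_i(v)$.
* **(T3)** $\lambda(0)\le\Theta(a-\sqrt v+2\gamma)+2L^{-1/4}$.
* **(T4)** If $\sqrt v\ge a+\gamma$, then $B_L$ contains no long site.
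* **(T5)** If $\sqrt v\le a-\gamma$, then $|\lambda(0)-\eta(v)|\le2L^{-1/4}$, the box $B_{L-2}$ contains a long site, and all long sites of $B_L$ are connected in $\mathcal V\cap B$.

**Lemma 4.2.** One can choose $\gamma=\gamma_L\to0$, with $\gamma_L\ge L^{-1/9}$, so that $\sup_{v\le A^2+1}\mathbb P^v[\ell\text{ is not }v\text{-typical}]$ is negligible.

*Proof.* Let $r=\lfloor L^{1/(8d)}\rfloor$. Let $F$ be either $\ell_0$, or a function of $\ell|_{B_r}$ bounded by a fixed constant. Put $X=\sum_{x\in B_L}F(\ell_{x+\cdot})$. By (F1) with $K=B_{2L}$, the variable $X$ is a function of a Poisson number $\mathcal N$ of independent walks, where $\mathbb E\mathcal N\le CL^{d-2}$.

Adding or removing a walk changes $X$ by at most $Cr^d\xi$. Here $\xi$ is the time that walk spends in $K$ plus the number of sites it visits there. Kac's moment formula gives $\|\xi\|_q\le C_qL^2$ for all $q$ (see [S1, Lemma 1.1]). Apply Burkholder's inequality given $\mathcal N$, and use that $j\mapsto\mathbb E[X\mid\mathcal N=j]$ is $Cr^dL^2$-Lipschitz. This gives
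$$\|X-\mathbb EX\|_q\le C_q\,r^dL^2L^{(d-2)/2}\le C_qL^{d-3/8}\qquad(q\ge2).$$
So a deviation of $X/|B_L|$ by $L^{-1/4}$ has negligible probability, uniformly in $v$. This gives (T1) and (T2).

Now fix $\gamma$, and let $F$ indicate that $0$ is connected in $\mathcal V$ to distance $r$. Suppose $|\sqrt v-a|\ge\gamma$. By (F2), $\mathbb E^vF=\eta(v)+O(e^{-r^c})$. Moreover, except with probability $CL^de^{-r^c}$, every site of $B_L$ connected to distance $r$ lies in an infinite cluster. Together with local uniqueness at scale $2L$ and the fact that $\Theta(\gamma)>0$, this gives (T3)–(T5).

If $|\sqrt v-a|<\gamma$, monotonicity gives $\mathbb E^vF\le\Theta(\gamma)+O(e^{-r^c})$, and (T3) follows.

For fixed $\gamma$ and large $L$, the errors coming from (F2) are below $e^{-(\log L)^2}$. The moment bounds do not depend on $\gamma$. So we may let $\gamma_L\to0$ slowly. ∎

Call $x$ *good* if, for every $j\le m$, the field of the first $j$ excursions at $x$ is $(j/b)$-typical. By (4.2) and Lemma 4.2, the probability $q_L$ under $Q^{\otimes m}$ of not being good is negligible. Let $n_x$ be the number of genuine excursions at $x$. At a good site,
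$$n_x\le m\ \Rightarrow\ \ell_{x+\cdot}\text{ is }(n_x/b)\text{-typical},\qquad n_x>m\ \Rightarrow\ \bar\ell\ge A^2-L^{-1/4}\text{ on }B(x,L).\tag{4.3}$$

## 5. The structure theorem

Let $N\to\infty$ through real values and put $L=\lfloor N^{1/(10d^2)}\rfloor$, so that $R^d\le N^{1/5}$. Given a function $f$, call $x$ *$f$-regular* if $\ell_{x+\cdot}$ is $v$-typical for some $v\in\{0,1/b,\dots,m/b\}$ with $|\sqrt v-f(x)|\le\gamma$.

**Theorem 5.1.** Let $u_N\to u>0$. Fix $p,t>0$ and an integer $A\ge\sqrt u+2$.

(i) With $\mathbb P^{u_N}$-probability at least $1-e^{-(t-o(1))N^{d-2}}$, there exist $f\in\sqrt{u_N}+\mathcal H$ with values in $[0,A]$, and a set $Z$, such that
$$\mathcal E(f)\le tN^{d-2},\qquad|Z|\le N^{d-3/2},$$
and every $x\in B_{N^p}\setminus Z$ with $f(x)\le A-1$ is $f$-regular.

(ii) Let $\varphi:\mathbb R^d\to(0,A-1)$ be Lipschitz and equal to $\sqrt u$ off a compact set. Put $f=\sqrt{u_N/u}\,\varphi(\cdot/N)$. With $\mathbb P^{u_N}$-probability at least $e^{-(\mathcal D(\varphi)+o(1))N^{d-2}}$, every site of $B_{N^p}$ is $f$-regular.

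*Proof.* (i) Take $f$ from Proposition 3.2 with $W=B_{N^p}$, and let $Z$ be the set of sites of $W$ that are not good. Suppose $x\in W$ is good and $f(x)\le A-1$. Then (3.2) and (4.3) give $n_x\le m$, and with (T1) they give $|\sqrt{n_x/b}-f(x)|\le CL^{-1/8}\le\gamma$. So $x$ is $f$-regular.

The lattice $4R\,\mathbb Z^d$ has at most $4^dN^{1/5}$ cosets. If $|Z|>N^{d-3/2}$, one coset contains at least $k=\lceil N^{d-7/4}\rceil$ sites of $Z$. By Lemma 4.1, this has probability at most $(2q_L|W|)^k\le e^{-k}$. Since $k/N^{d-2}\to\infty$, part (i) follows.

(ii) Fix $x$. Let $f'$ equal $f(x)$ on $B(x,R+1)$ and $f$ elsewhere. Then $d\mathbb P_f/d\mathbb P_{f'}=e^{\langle\ell,V\rangle}$, where $V=V_f-V_{f'}$ is supported in $B(x,R+2)$ and satisfies $|V|\le CR/N$. Since $R^{d+1}/N\to0$, (2.1) and (2.2) give $\mathbb E_{f'}e^{2\langle\ell,V\rangle}\le2$. By Cauchy–Schwarz and Lemma 4.1,
$$\mathbb P_f[x\text{ is not good}]\le2\sqrt{q_L}.$$

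Next take $V=\pm L^{-7/3}1_{B(x,L)}$ in (2.1). This gives $\log\mathbb E_fe^{\langle\ell-f^2,V\rangle}\le CL^{d-8/3}$. Hence
$$\mathbb P_f\big[\,|\bar\ell(x)-f(x)^2|>2L^{-1/4}\big]\le2\exp\big(-L^{d-31/12}+CL^{d-8/3}\big),$$
which is negligible.

By (4.3), (T1) and a union bound, the event $E$ that all sites of $B_{N^p}$ are $f$-regular satisfies $\mathbb P_f[E]\to1$. By dominated convergence, $\mathcal E(f)=(\mathcal D(\varphi)+o(1))N^{d-2}$. We conclude with the entropy inequality
$$\mathbb P^{u_N}[E]\ge\mathbb P_f[E]\exp\big(-(\mathcal E(f)+e^{-1})/\mathbb P_f[E]\big).\qquad∎$$

## 6. Two analytic lemmas

**Lemma 6.1 (small cuts cost nothing).** Fix $C_0$ and $t$. Let $g:\mathbb Z^d\to[-C_0,C_0]$ tend to $0$ at infinity, and let $|Z|\le N^{d-3/2}$. Suppose that the edges with no endpoint in $Z$ contribute at most $tN^{d-2}$ to $\mathcal E(g)$. Then there is $w\in D^1$, with values in $[\inf g,\sup g]$, such that
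$$\mathcal D(w)\le t+o(1),\qquad\|w-g(\lfloor N\cdot\rfloor)\|_{L^2(\mathbb R^d)}=o(1).$$
The errors are uniform in $g$ and $Z$.

*Proof.* Let $M=\lfloor N^{1-1/(2d)}\rfloor$, and put
$$\tilde g(z)=M^{-d}\int_{z+[0,M]^d}g(\lfloor y\rfloor)\,dy,\qquad w=\tilde g(N\cdot).$$
Write $\nabla_i$ for the forward difference in direction $i$. Then $\partial_i\tilde g(z)=\sum_xk_i(z,x)\nabla_ig(x)$, where
$$k_i(z,x)=M^{-d}\,1\{0\le x_i-\lfloor z_i\rfloor<M\}\prod_{j\ne i}\big|[z_j,z_j+M]\cap[x_j,x_j+1]\big|.$$
This kernel sums to $1$ in $x$, integrates to $1$ in $z$, and is at most $M^{-d}$. So it has norm at most $1$ from $\ell^2$ to $L^2$, and at most $M^{-d/2}$ from $\ell^1$ to $L^2$.

Split $\nabla g$ according to whether an edge touches $Z$. We get
$$\|\nabla\tilde g\|_2\le(2d\,tN^{d-2})^{1/2}+C|Z|M^{-d/2}.$$
The last term is $O(N^{(d-2)/2-1/4})$, which proves the energy bound.

For a lattice vector $|y|\le M$, the difference $g(\cdot+y)-g$ is a signed sum of at most $dM$ translates of the $\nabla_ig$. So it equals $h_1+h_2$, with $\|h_1\|_2^2\le CM^2N^{d-2}$ and $\|h_2\|_1\le CM|Z|$. Since the difference is bounded, its square is at most $C(h_1^2+|h_2|)$. Its squared $\ell^2$ norm is therefore $o(N^d)$. Averaging over shifts and rescaling gives the $L^2$ bound. ∎

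Write $\operatorname{vol}_s(w)=\int\Theta(w-s)$.

**Lemma 6.2.**

(a) The function $\Lambda$ is positive, finite and continuous on $(0,\infty)$. For all $w\in D^1$, $\ \mathcal D(w)\ge\Lambda(s)\operatorname{vol}_s(w)^\kappa$.

(b) Suppose $\limsup\mathcal D(w_k)\le\Lambda(s)$ and $\liminf\operatorname{vol}_s(w_k)\ge1$. Then, along a subsequence and after translations, $\Theta(w_k-s)\to\Theta(w-s)$ in $L^1$ for some minimizer $w$.

(c) Every minimizer is a translate of a radial non-increasing function.

*Proof.* (a) Finiteness is clear. Positivity follows from Sobolev's inequality, since $\operatorname{vol}_s(w)\le|\{w\ge s\}|$. The stated inequality follows by dilating space. For $s'\ge s$ and all real $r$,
$$\Theta\big(\tfrac{s'}{s}r-s'\big)\ge\Theta(r-s).\tag{6.1}$$
Hence $\Lambda(s)\le\Lambda(s')\le(s'/s)^2\Lambda(s)$.

(b) By (a), $\mathcal D(w_k)\to\Lambda(s)$ and $\operatorname{vol}_s(w_k)\to1$. The functions $(w_k-s/2)_+$ are bounded in $H^1$, and for large $k$ they are at least $s/2$ on sets of measure at least $1/2$. By Lieb's lemma [LL, Theorem 8.10], such a sequence has translates with a non-zero weak limit point. So we may assume that $w_k\to w\ne0$ weakly in $D^1$ and almost everywhere.

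Put $\sigma=\mathcal D(w)/\Lambda(s)\in(0,1]$. Then $\mathcal D(w_k-w)\to(1-\sigma)\Lambda(s)$. Let $0<\varepsilon<s$. On the set $\{|w|>\varepsilon\}$, which has finite measure, use upper semicontinuity of $\Theta$ and dominated convergence. Off this set, use $w_k\le w_k-w+\varepsilon$ and part (a). Letting $\varepsilon\to0$, we obtain
$$\limsup_k\int\big(\Theta(w_k-s)-\Theta(w-s)\big)_+\le(1-\sigma)^{1/\kappa}.$$
Therefore
$$1\le\operatorname{vol}_s(w)+(1-\sigma)^{1/\kappa}\le\sigma^{1/\kappa}+(1-\sigma)^{1/\kappa}.$$
Since $1/\kappa>1$, this forces $\sigma=1$ and $\operatorname{vol}_s(w)=1$. The positive parts above then tend to $0$ and the total integrals converge, which gives $L^1$ convergence.

(c) A minimizer $w$ is non-negative, since otherwise $w_+$ does better. By the Pólya–Szegő inequality, its symmetric decreasing rearrangement $w^*$ is also a minimizer. Adding a non-negative function preserves the constraint, so $w^*$ is superharmonic. Hence $-r^{d-1}\partial_rw^*$ is non-negative and non-decreasing in $r$. It follows that $\nabla w^*\ne0$ almost everywhere on $\{w^*<\operatorname{ess\,sup}w\}$. Under this condition, the Brothers–Ziemer theorem [BZ] says that $\mathcal D(w)=\mathcal D(w^*)$ forces $w$ to be a translate of $w^*$. ∎

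## 7. Proof of Theorem 1

Put $N=n^{1/d}$, so that $N^{d-2}=n^\kappa$, and write $u_N$ for $u_n$. Let $A=\lceil2a+2\sqrt u\rceil+2$ and $E_n=\{n\le|\mathcal C|<\infty\}$.

### Upper bound

By (F2), choose $p\ge2$ so that the event $\{N^p/2\le\operatorname{diam}\mathcal C<\infty\}$ has probability at most $e^{-N^d}$ for large $N$. Let $\mathcal G_t$ be the event of Theorem 5.1(i) with this event removed. Put $\rho=\overline{1_{\mathcal C}}$ and $\rho_N=\rho(\lfloor N\cdot\rfloor)$, so that $\int\rho_N=|\mathcal C|/n$.

**Claim.** On $\mathcal G_t\cap E_n$ there is $w\in D^1$ such that, with deterministic errors,
$$\mathcal D(w)\le t+o(1),\qquad\int\big(\rho_N-\Theta(w-s)\big)_+=o(1).\tag{7.1}$$

*Proof.* Every site of $\mathcal C$ is long, and $\Omega=\{\rho>0\}$ lies in $B_{N^p}$. Put $a'=a-2\gamma$. If $u>u_*$, set $g=|f-\sqrt{u_N}|$. If $u<u_*$, set
$$g=\begin{cases}a'+|f-a'|-\sqrt{u_N}&\text{on }\Omega,\\ f-\sqrt{u_N}&\text{off }\Omega.\end{cases}$$

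We check that $|g(x)-g(y)|\le|f(x)-f(y)|$ for neighbours $x,y\notin Z$. This is clear unless $u<u_*$ and exactly one endpoint, say $x$, lies in $\Omega$. In that case, suppose $f(x)<a'$. Then (T5) applies at $x$, so all long sites of $B(x,L)$ belong to $\mathcal C$. One of them lies in $B(x,L-2)\subset B(y,L)$, which contradicts $y\notin\Omega$. Hence $f(x)\ge a'$, and the two formulas for $g$ agree at $x$. So Lemma 6.1 applies to $g$.

Next we show that, for $x\in\Omega\setminus Z$,
$$g(x)\ge s-o(1),\qquad\rho(x)\le\Theta\big(g(x)-s+o(1)\big)+o(1).\tag{7.2}$$
If $f(x)>A-1$, then $g(x)-s\ge a$ by the choice of $A$, and both bounds are trivial. Otherwise $x$ is $f$-regular. In both phases $g-s\ge a-f-o(1)$ on $\Omega$, so the second bound follows from $\rho\le\lambda$ and (T3). The first bound is immediate if $u<u_*$. If $u>u_*$, it holds because (T4) forces $f(x)<a+2\gamma$.

Let $w_0$ be the function given by Lemma 6.1. By (7.2), there is $\varepsilon_N\to0$ such that, outside a set of measure $o(1)$,
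$$\rho_N\le\Theta(w_0-s+\varepsilon_N)+\varepsilon_N1\{w_0\ge s/2\}.$$
By Sobolev's inequality, $\{w_0\ge s/2\}$ has bounded measure. Since $\rho_N\le1$, (6.1) shows that $w=\frac s{s-\varepsilon_N}w_0$ satisfies (7.1). ∎

On $\mathcal G_t\cap E_n$, (7.1) gives $\operatorname{vol}_s(w)\ge1-o(1)$. By Lemma 6.2(a), this is impossible for large $n$ if $t<\Lambda(s)$. Hence, for every $t<\Lambda(s)$,
$$\mathbb P^{u_N}[E_n]\le\mathbb P^{u_N}[\mathcal G_t^c]\le e^{-(t-o(1))n^\kappa}.$$

### Lower bound

Let $t>\Lambda(s)$, and choose $\varepsilon\in(0,a)$ with $\Lambda(s+4\varepsilon)<t$. There is a smooth, compactly supported, radial non-increasing $w$ with
$$\mathcal D(w)<t,\qquad\operatorname{vol}_{s+3\varepsilon}(w)>1 .$$
To obtain it, dilate a radial minimizer for $\Lambda(s+4\varepsilon)$ slightly, subtract a small constant, take the positive part and mollify. Fatou's lemma gives the volume bound.

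The set $O=\{w\ge s+3\varepsilon\}$ is a closed ball. Put
$$\varphi_0=\sqrt u-w\quad\text{if }u>u_*,\qquad\varphi_0=a+\varepsilon-|w-s-\varepsilon|\quad\text{if }u<u_*.$$
In both cases $\varphi_0=\sqrt u$ off a compact set, and $a-\varphi_0\ge w-s-2\varepsilon$ on $O$. For small $\varepsilon'>0$, the function $\varphi=\varphi_0\vee\varepsilon'$ therefore satisfies
$$\mathcal D(\varphi)<t,\qquad\varphi\le a-\varepsilon\ \text{ on }O,\qquad\int_O\eta(\varphi^2)>1 .$$
Also $\varphi>a$ on some sphere $\Sigma$ surrounding $O$. Take a large sphere if $u>u_*$, and one on which $w=s+\varepsilon$ if $u<u_*$.

On the event of Theorem 5.1(ii), (T5) applies at every site of the connected set $NO\cap\mathbb Z^d$. So the long sites of the boxes $B(x,L)$, $x\in NO$, all lie in one cluster $\mathcal C'$. For large $N$,
$$|\mathcal C'|=\sum_x\overline{1_{\mathcal C'}}(x)\ge\sum_{x\in NO}\lambda(x)>n .$$
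All sites of $\mathcal C'$ are long. By (T4), no long site lies within distance $1$ of $N\Sigma$. Hence $\mathcal C'$ lies inside $N\Sigma$.

A union bound over the $O(N^d)$ sites inside $N\Sigma$, together with translation invariance, gives a constant $C_1$ such that, for large $n$,
$$\mathbb P^{u_n}\big[\,|\mathcal C|\ge n,\ \mathcal C\subset B_{C_1n^{1/d}}\big]\ge e^{-tn^\kappa}.\tag{7.3}$$
This proves the limit in Theorem 1.

### Shape

Take $t=\Lambda(s)+\varepsilon$. By (7.3), $\mathbb P^u[\mathcal G_t\mid E_n]\to1$. On $\mathcal G_t\cap E_n$, the function $w$ of the Claim satisfies
$$1-o(1)\le\operatorname{vol}_s(w)\le1+C\varepsilon,$$
where the upper bound is Lemma 6.2(a). Since $\int\rho_N\ge1$, (7.1) gives $\|\rho_N-\Theta(w-s)\|_1\le C\varepsilon+o(1)$.

By Lemma 6.2(b), the $L^1$ distance from $\Theta(w-s)$ to the minimizing densities is arbitrarily small when $\varepsilon$ is small and $n$ is large. Finally, $\rho_N\,dz$ is obtained from the empirical measure of $\mathcal C$ by moving mass a distance $O(L/N)$. The remaining assertions are contained in Lemma 6.2. ∎

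## 8. Proof of Theorem 2

In this section $N$ is the side of the torus, $\Lambda=\Lambda(s)$, and the scale $L$ is chosen afresh. We keep $A$ from Section 7. Start the walk at $0$ and run it in continuous time. Let $\tau$ be the time of jump number $\lfloor uN^d\rfloor+1$. Let $\ell$ be the occupation field up to time $\tau$, and $n_x$ the number of excursions at $x$ begun before $\tau$. We work on the event $|\tau N^{-d}-u|\le1/N$, whose probability tends to $1$.

### The local level

Let $3R<N$, and let $x$ satisfy $0\notin x+U$. We show that, except with negligible probability,
$$x\text{ is good}\quad\text{and}\quad|\bar\ell(x)-u|\le L^{-1/4}.\tag{8.1}$$
The first part is Lemma 4.1. For the second, let $\pi$ be the uniform law on $B(x,L)$ and put $h=\int_0^\infty(e^{t\Delta}\pi-N^{-d})\,dt$. The integrand is bounded by $C(L^{-d}\wedge t^{-d/2})$. So $|h|\le CL^{2-d}$ and $-\Delta h=\pi-N^{-d}$.

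Take $f=1\pm L^{d-7/3}h=1+O(L^{-1/3})$. Optional stopping for the martingale in Lemma 3.1 gives $E\,e^{\langle\ell,-\Delta f/f\rangle}\le2$. The exponent equals
$$\pm L^{d-7/3}\Big[(1+O(L^{-1/3}))\,\bar\ell(x)-(1+O(L^{-1/3}))\,\tau N^{-d}\Big].$$
Hence $\bar\ell(x)=u+O(L^{-1/3})$ except with probability $4\exp(-L^{d-8/3})$. This proves (8.1).

Suppose that (8.1) holds and that the last site of the walk is outside $x+U$. By (4.3) and (T1):

> **(8.2)** On $x+B$, the field $\ell$ is that of the first $n_x$ excursions, it is $(n_x/b)$-typical, and $|n_x/b-u|\le2L^{-1/4}$.

### Upper bound

Let $\zeta>d/\Lambda$ and $n=\lceil(\zeta\log N)^{1/\kappa}\rceil$. Fix $0<\alpha<\min(1,\zeta\Lambda-d)$. At a site at distance $r\ge r_0:=n^{1/(2d)}$ from $0$, use the scale
$$L(r)=\big\lfloor\big(\tfrac12(r\wedge N^\alpha)\big)^{1/(2d)}\big\rfloor .$$
The failure probabilities in (8.1) are negligible in $L(r)$, so their sum over these sites tends to $0$.

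Consider the event that, for some $j$ with $|j/b-u|\le2L^{-1/4}$, the first $j$ excursions at $x$ leave $x$ not long but in a cluster of at least $n$ sites. By Lemma 4.1, (4.2) and Theorem 1, its probability is at most
$$Cm^{3/2}\sup_{|v-u|\le2L(r_0)^{-1/4}}\mathbb P^v[E_n]\le N^{\alpha-\zeta\Lambda+o(1)}=o(N^{-d}).$$

By time reversal, the same conclusions hold with distances measured from the last site of the walk. Let $r(x)$ be the distance from $x$ to the nearer endpoint of the walk. Put $L_x=L(r(x))$ and $\mathbb T'=\{x:r(x)\ge r_0\}$. By (8.2), with probability tending to $1$, every $x\in\mathbb T'$ has the following two properties at scale $L_x$:

* the field around $x$ is $v$-typical for some $v=u+o(1)$;
* $x$ is long if its cluster has at least $n$ sites.

Fewer than $n$ sites lie outside $\mathbb T'$, so every cluster with at least $n$ sites meets $\mathbb T'$. If $u>u_*$, (T4) now gives $M_1<n$.

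If $u<u_*$, (T5) assigns to each $x\in\mathbb T'$ the cluster containing the long sites of $B(x,L_x)$. For neighbours $x,y$ we may assume $L_x\le L_y\le L_x+1$. A site of $B(y,L_y-2)$ that is long at scale $L_y$ lies in $B(x,L_x)$ and is long at scale $L_x$. So $x$ and $y$ are assigned the same cluster.

Since $\mathbb T'$ is connected, all its sites are assigned one cluster, and every other cluster has fewer than $n$ sites. By (T5), this cluster has density $\eta(u)+o(1)$ in $B(x,L_x)$ whenever $r(x)\ge N^\alpha$. Hence $M_1=(\eta(u)+o(1))N^d$ and $M_2<n$.

### Lower bound

Let $0<\zeta<d/\Lambda$ and define $n$ as before. Choose $t>\Lambda$ and $\alpha>0$ with $\zeta t+(d+2)\alpha<d$. Put $L=L(N^\alpha)$, $\varepsilon=L^{-1/8}$ and $v=u-2\varepsilon$.

Let $E$ be the event in (7.3). It depends only on the field in $B'=B_{C_1n^{1/d}+1}$, and $\mathbb P^v[E]\ge N^{-\zeta t-o(1)}$. By Lemma 4.2 and (4.3), under $\mathbb P^v$ we have $|n_0/b-v|\le\varepsilon$ except with negligible probability. By Lemma 4.1, there is therefore some $j$ with
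$$|j/b-v|\le\varepsilon,\qquad Q_j[E]\ge N^{-\zeta t-\alpha}.$$

Let $H$ be the event that the first $j$ excursions realize $E$ and the next $\lceil4\varepsilon b\rceil$ avoid $B'$. A $Q$-excursion hits $B'$ with probability at most $\mathrm{cap}(B')/b\le C(\log N)/b$. Hence
$$q:=Q^{\otimes m}[H]\ge N^{-\zeta t-\alpha-o(1)}.$$

Choose $k\ge cN^{d-d\alpha}$ sites at distance greater than $3R$ from each other and from $0$. Apply Lemma 4.1 to single sites and to pairs. The number of chosen sites at which $H$ occurs has mean $(1+o(1))kq\to\infty$, and second moment at most $(1+o(1))(k^2q^2+kq)$.

So, with probability tending to $1$, $H$ occurs at two or more of these sites and (8.1) holds at all of them. At one such site $x$, the last site of the walk is outside $x+U$. By (8.2), $j\le n_x\le j+4\varepsilon b$. Thus $x$ lies in a vacant cluster with at least $n$ sites that is contained in $x+B'$. This cluster is not the giant one. Letting $\zeta\to d/\Lambda$ in both bounds finishes the proof. ∎

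## 9. Proof of Theorem 3

We return to the scale $L$ of Section 5.

**(a)** Each $\theta_i$ is Lipschitz, because raising the level by $\varepsilon$ changes $\ell$ on a finite set $K$ with probability at most $\varepsilon\,\mathrm{cap}K$. Bounded sequences in $D^1$ have subsequences that converge weakly and almost everywhere. So the infimum defining $I$ is attained when it is finite, and the sets $K_t=\{I\le t\}$ are compact.

By Riemann integrability of the $\chi_i$, replacing $F_i(\ell_{x+\cdot})$ by its average over $B(x,L)$ changes $Y_N$ by $o(1)$. By (T2), this average is $\theta_i(f(x)^2)+o(1)$ at each $f$-regular site.

On the event of Theorem 5.1(i), apply Lemma 6.1 to $g=f-\sqrt u$. We obtain a profile $\varphi$ with $\mathcal D(\varphi)\le t+o(1)$ and
$$|Y_N-Y(\varphi)|\le CN^{-d}|\{f>A-1\}|+o(1)\le C\Big(\frac t{(A-1-\sqrt u)^2}\Big)^{1/\kappa}+o(1).$$
The last step is Sobolev's inequality. Taking $A$ large and using $K_t=\bigcap_{t'>t}K_{t'}$, we get, for all $t,\varepsilon>0$,
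$$\mathbb P^u[\operatorname{dist}(Y_N,K_t)>\varepsilon]\le e^{-(t-o(1))N^{d-2}}.$$
A closed set on which $I>t$ is at positive distance from $K_t$. This gives the upper bound.

For the lower bound, let $\varphi$ be a profile. Choose $w_j\in C_c^\infty$ converging to $\varphi-\sqrt u$ in energy and almost everywhere. Put $\varphi_j=(\sqrt u+w_j)\vee j^{-1}$. Then $\limsup\mathcal D(\varphi_j)\le\mathcal D(\varphi)$ and $Y(\varphi_j)\to Y(\varphi)$. On the event of Theorem 5.1(ii) for $\varphi_j$, we have $Y_N=Y(\varphi_j)+o(1)$. This gives the lower bound for open sets.

**(b)** The lower bound is due to Sznitman. He proves it, with the constant $J$, for the smaller event that at most a fraction $\nu$ of $B_N$ is connected to the boundary of $B_N$ [S2, (0.10)–(0.11)]. His infimum is over $\varphi\ge\sqrt u$. Replacing $\varphi$ by $\varphi\vee\sqrt u$ shows that it equals $J$.

For the upper bound, take $A$ as in Section 7. Let $\mathcal F$ be the union of the finite vacant clusters that meet $B_{2N}$. By (F2), choose $p\ge2$ so that $\mathcal F\subset B_{N^p/2}$ except with probability $e^{-N^d}$. Let $\mathcal G'_t$ be the intersection of this event with that of Theorem 5.1(i).

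On $\mathcal G'_t$, let $\Omega$ be the set of $x$ such that $B(x,L)$ contains a long site of $\mathcal F$. With $a'=a-2\gamma$, put
$$g=(f\vee a')-\sqrt u\ \text{ on }\Omega,\qquad g=f-\sqrt u\ \text{ off }\Omega .$$
By (T5), a site $x\in\Omega\setminus Z$ with $f(x)<a'$ has all its neighbours in $\Omega$. So Lemma 6.1 applies to $g$, exactly as in Section 7.

Let $x\in B_N\setminus Z$. If $\sqrt u+g(x)<a'$, then $x\notin\Omega$, so every long site of $B(x,L)$ lies in $\mathcal C_\infty$. By (T5),
$$\overline{1_{\mathcal C_\infty}}(x)\ge\underline\eta\big((\sqrt u+g(x)+2\gamma)^2\big)-o(1).$$
If $\sqrt u+g(x)\ge a'$, this inequality is trivial.

Suppose the event in (b) meets $\mathcal G'_t$ for infinitely many $N$. Along these $N$, Lemma 6.1 gives profiles $\varphi_N$ and numbers $\varepsilon_N\to0$ with
$$\mathcal D(\varphi_N)\le t+o(1),\qquad2^{-d}\int_{[-1,1]^d}\underline\eta\big((\varphi_N+\varepsilon_N)^2\big)\le\nu+o(1).$$
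Pass to a subsequence that converges weakly and almost everywhere. Since $\underline\eta$ is lower semicontinuous, Fatou's lemma shows that the limit is admissible for $J$. Hence $J\le t$.

So for every $t<J$ and all large $N$, the event in (b) is disjoint from $\mathcal G'_t$. Its probability is therefore at most $e^{-(t-o(1))N^{d-2}}$. ∎

## References

[BS] I. Benjamini, A.-S. Sznitman. Giant component and vacant set for random walk on a discrete torus. *J. Eur. Math. Soc.* 10 (2008).

[BZ] J. Brothers, W. Ziemer. Minimal rearrangements of Sobolev functions. *J. Reine Angew. Math.* 384 (1988).

[Ce] R. Cerf. Large deviations for three dimensional supercritical percolation. *Astérisque* 267 (2000).

[DGRST] H. Duminil-Copin, S. Goswami, P.-F. Rodriguez, F. Severo, A. Teixeira. Phase transition for the vacant set of random walk and random interlacements. arXiv:2308.07919.

[GRS1] S. Goswami, P.-F. Rodriguez, Y. Shulzhenko. Strong local uniqueness for the vacant set of random interlacements. arXiv:2503.14497.

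[GRS2] S. Goswami, P.-F. Rodriguez, Y. Shulzhenko. Sharp connectivity bounds for the vacant set of random interlacements. arXiv:2504.02777.

[La] G. Lawler. *Intersections of Random Walks*. Birkhäuser, 1991.

[LL] E. Lieb, M. Loss. *Analysis*, 2nd ed. AMS, 2001.

[LS1] X. Li, A.-S. Sznitman. A lower bound for disconnection by random interlacements. *Electron. J. Probab.* 19 (2014).

[LS2] X. Li, A.-S. Sznitman. Large deviations for occupation time profiles of random interlacements. *Probab. Theory Relat. Fields* 161 (2015).

[NS] M. Nitzschner, A.-S. Sznitman. Solidification of porous interfaces and disconnection. *J. Eur. Math. Soc.* 22 (2020).

[PS] C. Panagiotis, F. Severo. Analyticity of Gaussian free field percolation observables. arXiv:2108.05294.

[PT] S. Popov, A. Teixeira. Soft local times and decoupling of random interlacements. *J. Eur. Math. Soc.* 17 (2015).

[S0] A.-S. Sznitman. Vacant set of random interlacements and percolation. *Ann. of Math.* 171 (2010).

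[S1] A.-S. Sznitman. On bulk deviations for the local behavior of random interlacements. arXiv:1906.05809.

[S2] A.-S. Sznitman. On the cost of the bubble set for random interlacements. arXiv:2105.12110.

[S3] A.-S. Sznitman. On macroscopic holes in some supercritical strongly dependent percolation models. *Ann. Probab.* 47 (2019).

[TW] A. Teixeira, D. Windisch. On the fragmentation of a torus by random walk. *Comm. Pure Appl. Math.* 64 (2011).
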